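\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Dav}{\mathsf{D}}
\newcommand{\cW}{\mathcal{W}}

\title{The Davenport constant of $\ZZ_n^r$ for large $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It has been known since 1969 that every sequence of $r(n-1)+1$ elements of $\ZZ_n^r$ has a nonempty subsequence with sum zero, provided that $n$ is a prime power or $r\le 2$. A long-standing conjecture asserts that this proviso is unnecessary. We prove the conjecture for every $r$ and all $n\ge n_0(r)$. We deduce it from a stability theorem, sharp up to constants, for long zero-sum-free sequences. The proof combines an inverse theorem for sequences with polynomially many subset sums and a rigidity theorem for lattice-free zonotopes.
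\end{abstract}

\maketitle

\section{Introduction}

\subsection{Subset sums and the Davenport constant}
For a finite sequence $A$ in an abelian group, write $\FS(A)$ for the set of sums of its subsequences. Inverse problems for subset sums ask what $A$ looks like when these sums are unusually few or avoid a prescribed value. Carpenter, Defant, and Kravitz~\cite{CDK26} showed that a set of positive reals with quadratically many subset sums is one-dimensional, apart from boundedly many ``junk'' elements. They asked what happens with polynomially many subset sums, where higher-dimensional structure appears. This paper concerns a classical problem in that range.

A sequence is \emph{zero-sum-free} if no nonempty subsequence has sum zero. The \emph{Davenport constant} $\Dav(G)$ of a finite abelian group $G$ is one more than the largest length of a zero-sum-free sequence in $G$. When $G$ is the class group of a number field, $\Dav(G)$ is the largest number of prime ideal factors of an irreducible integer. It also figures in the proof that there are infinitely many Carmichael numbers~\cite{AGP94}.

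Repeating each element of a basis $n-1$ times shows that $\Dav(\ZZ_n^r)\ge r(n-1)+1$. It is a well-known conjecture (see \cite{AFK84,GG06,Gir18}) that
\begin{equation}\label{eq:conj}
\Dav(\ZZ_n^r)=r(n-1)+1.
\end{equation}
Olson~\cite{Ols69} and, independently, Kruyswijk (see \cite{EB69}) proved this when $n$ is a prime power or $r\le2$. For $r=3$ it is also known for $n=2p^a$ and $n=3\cdot2^a$ \cite{EB69,EBK69}. The analogous formula for general groups fails in every rank $r\ge4$~\cite{GS92}. For fixed $r$ and arbitrary $n$, Alon and Dubiner~\cite{AD95} proved that $\Dav(\ZZ_n^r)=O_r(n)$. Girard~\cite{Gir18} then obtained the asymptotically sharp bound $rn+O_r(n/q)$, where $q$ is the largest prime power dividing $n$; the error term can be of order $n/\log n$. See \cite{HZ26,Liu26} for recent sharp results on zero-sum-free sequences with distinct terms.

\subsection{Main results}
Our first theorem proves \eqref{eq:conj} for all but finitely many moduli in each rank.

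\begin{theorem}\label{thm:main}
For every positive integer $r$ there is some $n_0(r)$ such that $\Dav(\ZZ_n^r)=r(n-1)+1$ for all integers $n\ge n_0(r)$.
\end{theorem}

The proof uses compactness and gives no explicit value of $n_0(r)$.

There are many extremal sequences. If $e_1,\dots,e_r$ is a basis of $\ZZ_n^r$, then any sequence consisting of $n-1$ terms from each of the cosets $e_j+\langle e_1,\dots,e_{j-1}\rangle$ is zero-sum-free. Our second theorem says that every long zero-sum-free sequence is close to one of these.

\begin{theorem}\label{thm:stability}
For every positive integer $r$ there is a constant $C_r$ such that the following holds for all $n\ge2$ and $k\ge1$. If $S$ is a zero-sum-free sequence in $\ZZ_n^r$ of length at least $rn-k$, then $\ZZ_n^r$ has a basis $e_1,\dots,e_r$ such that each coset $e_j+\langle e_1,\dots,e_{j-1}\rangle$ contains at least $n-C_rk$ terms of $S$.
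\end{theorem}

Deleting terms from the examples above shows that the linear dependence on $k$ is necessary. For $r=2$, the sequences of exactly maximal length were classified by Reiher~\cite{Rei10} and by Gao, Geroldinger, and Grynkiewicz~\cite{GGG10}.

The triangular structure in Theorem~\ref{thm:stability} comes from a statement about zonotopes. Fix $v_1,\dots,v_m\in\QQ^d$. Call a weight vector $\mu\in\RR_{\ge0}^m$ \emph{free} if there is no nonempty $I\subseteq[m]$ admitting reals $0<x_i<\mu_i$ ($i\in I$) with
\[
\sum_{i\in I}x_iv_i\in\sum_{i\in I}\ZZ v_i .
\]
This is a continuous analogue of being zero-sum-free, in which $\mu_i$ stands for a multiplicity divided by $n$.

\begin{theorem}\label{thm:rigid}
Let $d\ge1$ and $v_1,\dots,v_m\in\QQ^d$. There is a constant $C$, depending on these vectors, such that the following holds for all $\delta\ge0$. If $\mu$ is free and $\sum_i\mu_i\ge d-\delta$, then $\sum_{i:\,v_i=v}\mu_i\ge1-C\delta$ for some vector $v$.
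\end{theorem}

\subsection{Notation and terminology}
Sequences are unordered and may have repetitions. Inclusion, union, and disjointness of sequences refer to their terms, and $|A|$ denotes length. We write $[m]:=\{1,\dots,m\}$, and $kQ$ is the $k$-fold sumset of a set $Q$. For $y\in\ZZ_n$, let $\|y\|$ be the least absolute value of an integer representing $y$. The notation $X\ll Y$ means $X=O(Y)$, and $X\asymp Y$ means $X\ll Y\ll X$. We often use the fact that a copy of $\ZZ_n^j$ is a direct summand of any subgroup of $\ZZ_n^r$ containing it.

\subsection{Outline}
Section~\ref{sec:exact} deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:stability}. Section~\ref{sec:zono} proves Theorem~\ref{thm:rigid} and a covering criterion for zonotopes. Section~\ref{sec:stab} proves Theorem~\ref{thm:stability}, and Section~\ref{sec:further} lists some remaining questions.

\section{From stability to the exact value}\label{sec:exact}

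Olson's group algebra argument requires the modulus to be a prime power. In the presence of triangular structure, a single large prime power factor turns out to be enough.

Fix a basis $e_1,\dots,e_r$ of $\ZZ_n^r$, put $G_j:=\langle e_1,\dots,e_j\rangle$, and let $q$ be a power of a prime $p$ with $q\mid n$. Identify the reduction of $G_j$ modulo $q$ with $\ZZ_q^j$. For $y\in G_j$, write $X^y$ for the corresponding element of $\mathbb F_p[\ZZ_q^j]$, and write $f(y)$ for the coefficient of $X^y$ in $f$. The augmentation ideal $\mathfrak m_j$ is generated by $1-X^{e_1},\dots,1-X^{e_j}$, whose $q$th powers vanish. Hence $\mathfrak m_j^{j(q-1)+1}=0$.

\begin{lemma}\label{lem:olson}
For $j\in[r]$, let $L_j$ be a sequence of $n-1-t_j$ elements of $e_j+G_{j-1}$, where $t_j\ge0$ and $t_1+\dots+t_r<q$. Put $d_j:=t_1+\dots+t_j$. Then for $0\le j\le r$ there is some $f_j\in\mathfrak m_j^{j(q-1)-d_j}$ with $f_j(0)=1$ such that every $y\in G_j$ with $f_j(y)\ne0$ lies in $\FS(L_1\cup\dots\cup L_j)$.
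\end{lemma}

\begin{proof}
Take $f_0:=1$. Given $f_j$, write $e:=e_{j+1}$ and $t:=t_{j+1}$, and let $e+a_1,\dots,e+a_m$ be the terms of $L_{j+1}$. Let $E_l$ be the $l$th elementary symmetric polynomial in the elements $1-X^{a_i}$, so that $E_lf_j=0$ for $l>d_j$. Since $1-zX^a=(1-z)+z(1-X^a)$, we have
\begin{equation}\label{eq:gen}
f_j\prod_{i=1}^m(1-zX^{a_i})=(1-z^q)^{n/q-1}P(z),\qquad P(z):=\sum_{l=0}^{d_j}z^l(1-z)^{q-1-t-l}E_lf_j .
\end{equation}
Here $P$ is a polynomial of degree at most $q-1-t$. The element $f_{j+1}:=P(X^e)$ lies in the required ideal and satisfies $f_{j+1}(0)=1$.

Suppose that $f_{j+1}(y+ke)\ne0$, where $y\in G_j$ and $0\le k<n$. The remainder $k_0$ of $k$ modulo $q$ is then at most $q-1-t$. For $I\subseteq[m]$, put $a_I:=\sum_{i\in I}a_i$ and $g(I):=f_j(y-a_I)$. It suffices to find a $k$-element set $I$ with $g(I)\neq0$. Comparing coefficients in \eqref{eq:gen} provides such sets of sizes $k_0$ and $n-q+k_0$.

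For the intermediate sizes we argue as in Heged\H us's lemma~\cite{Heg10}. Suppose that $g(I)\ne0$ and $|I|\le n-3q+k_0$. There is a set $J\subseteq[m]\setminus I$ of size $2q-1$, and we claim that
\[
f_j\sum_{I'\subseteq J,\ |I'|=q}X^{a_{I'}}=f_j .
\]
Indeed, expand the sum in terms of the elements $X^{a_i}-1$. A product of $l$ of them has coefficient $\binom{2q-1-l}{q-1}$, which by Lucas's theorem is $1$ for $l=0$ and $0$ for $0<l<q$. Products with $l=q$ annihilate $f_j$. The claim follows, and it gives a $q$-element set $I'\subseteq J$ with $g(I\cup I')\ne0$. Repeating this step reaches all of the sizes $k_0+q,\dots,n-2q+k_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:stability}]
Suppose that $S$ is zero-sum-free of length $r(n-1)+1$. Theorem~\ref{thm:stability} provides a basis and disjoint subsequences $L_j$ in $e_j+G_{j-1}$ of lengths $n-1-t_j$, with $0\le t_j=O_r(1)$. The largest prime power $q$ dividing $n$ tends to infinity with $n$, so Lemma~\ref{lem:olson} applies when $n$ is large. The remaining terms of $S$ form a sequence $J$ of length $d_r+1$. Therefore
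\[
f_r\prod_{a\in J}(1-X^a)=0.
\]
Examine the coefficient of $X^0$. Since $f_r(0)=1$, some nonempty subsequence of $J$ has a sum $\sigma$ with $f_r(-\sigma)\ne0$. Then $-\sigma\in\FS(L_1\cup\dots\cup L_r)$, a contradiction.
\end{proof}

\section{Zonotopes in $\RR^d$}\label{sec:zono}

For vectors $v_i\in\ZZ^d$ with positive weights $\mu_i$, put $Z(\mu):=\sum_i[0,\mu_iv_i]$, and let $\mu(W)$ be the total weight of the vectors in a subspace $W$. Call the family \emph{balanced} if all $v_i$ are nonzero, the total weight is $d$, and $\mu(W)<\dim W$ whenever $0\ne W\ne\RR^d$.

We study lattice points in $Z(\mu)$ through the hypersurfaces $x^{v_i}=1$ in the torus $(\CC^\times)^d$. Positivity on toric varieties has previously been related to lattice width~\cite{AI20}, and logarithmic forms of extreme weight are central to~\cite{BD25}.

Consider a top-degree rational form, possibly multiplied by rational powers of functions. Its \emph{log discrepancy} along a prime divisor of a smooth birational model is one plus its order of vanishing there. The form is \emph{log canonical} if all log discrepancies are nonnegative, and \emph{klt} if all are positive. Both properties can be checked on one log resolution. Passing to a finite cover multiplies log discrepancies by ramification indices.

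For linear forms $\ell_i(t)=\langle v_i,t\rangle$, blowing up the intersections of the hyperplanes $\ell_i=0$ in order of increasing dimension gives a log resolution~\cite{DP95}. The divisor corresponding to a span $W$ of some of the $v_i$ has log discrepancy $\dim W-\mu(W)$ for the form $\prod_i\ell_i^{-\mu_i}\,dt$. This gives the following fact for rational weights.
\begin{itemize}
\item[(A)] The form $\prod_i\ell_i^{-\mu_i}\,dt$ is log canonical on $\CC^d$ if $\mu(W)\le\dim W$ for all $W$. It is klt away from the origin if the family is balanced.
\end{itemize}

\subsection{Covering}
We use the Nadel Vanishing Theorem \cite[Theorem 9.4.8]{Laz04}: If $\Delta$ is an effective $\QQ$-divisor on a smooth complex projective variety $X$, and $M$ is an integral divisor with $M-\Delta$ nef and big, then $H^1(X,\mathcal O(K_X+M)\otimes\mathcal J(\Delta))=0$. In particular, if the zero scheme of the multiplier ideal $\mathcal J(\Delta)$ has an isolated point, then $K_X+M$ has a nonzero section.

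\begin{lemma}\label{lem:cover}
If the weight outside each proper subspace $W\subset\RR^d$ exceeds $d-\dim W$, then $Z(\mu)+\ZZ^d=\RR^d$.
\end{lemma}

\begin{proof}
We induct on $d$. We may assume that the vectors are nonzero and the weights are rational. Choose a minimal subspace $V$ with $\mu(V)>\dim V$; it is spanned by some of the $v_i$. The hypothesis holds for the vectors in $V$, and also for the images of the other vectors in $\RR^d/V$. So we are done by induction unless $V=\RR^d$. In that case $\theta\mu$ is balanced for some rational $\theta<1$.

Since $Z(\mu)+\ZZ^d$ is closed, it suffices to find a lattice point in each rational translate $P$ of $Z(\mu)$. Let $X$ be a smooth projective toric variety whose fan refines the arrangement $\{v_i^\perp\}$, and let $L$ be the nef and big invariant $\QQ$-divisor with polytope $P$. The sections of $K_X+\lceil L\rceil$ are spanned by the monomials whose exponents lie in the interior of $P$.

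Let $E_i$ be the closure of $\{x^{v_i}=1\}$ in $X$. Then $\sum_i\mu_iE_i\sim_\QQ L$. Put
\[
\Delta:=\theta\sum_i\mu_iE_i+\lceil L\rceil-L,
\]
so that $\lceil L\rceil-\Delta\sim_\QQ(1-\theta)L$ is nef and big. In logarithmic coordinates near the identity of the torus, $\Delta$ is a balanced hyperplane arrangement. It has multiplicity $d$ at the identity, so $\mathcal J(\Delta)$ vanishes there. By (A), this zero is isolated. Nadel's theorem now produces the lattice point.
\end{proof}

We will apply this lemma in a dual form.

\begin{proposition}\label{prop:norm}
Let $w_1,\dots,w_m$ span $\RR^d$, and suppose that $Z:=\sum_i[0,w_i]$ satisfies $Z+\ZZ^d\ne\RR^d$. Then there is a norm $h$ on $\RR^d$ such that
\[
h(w_1)+\dots+h(w_m)\le\lambda_1+\dots+\lambda_d,
\]
where the $\lambda_i$ are the successive minima of $\ZZ^d$ with respect to $h$.
\end{proposition}

\begin{proof}
Choose $\varepsilon>0$ with $(1+\varepsilon)Z+\ZZ^d\ne\RR^d$, and let $g(\xi):=(1+\varepsilon)\sum_i|\langle\xi,w_i\rangle|$ be the width function of $(1+\varepsilon)Z$ on the unit sphere. For each set $B$ of $d$ independent lattice vectors, put $g_B(\xi):=\sum_{u\in B}|\langle\xi,u\rangle|$.

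No convex combination of the $g_B$ is pointwise less than $g$. Otherwise, after slightly enlarging its coefficients, we would obtain the width function of a zonotope that satisfies the hypothesis of Lemma~\ref{lem:cover} and has a translate inside $(1+\varepsilon)Z$.

Use the Hahn--Banach Theorem to separate these convex combinations from the open convex set of continuous functions that are pointwise less than $g$. This gives a nonzero positive measure $\sigma$ with $\int g\,d\sigma\le\int g_B\,d\sigma$ for all $B$. Thus the seminorm $h(u):=\int|\langle\xi,u\rangle|\,d\sigma(\xi)$ satisfies
\[
0<(1+\varepsilon)\sum_ih(w_i)\le\inf_B\sum_{u\in B}h(u).
\]
Adding a small multiple of the Euclidean norm to $h$ completes the proof.
\end{proof}

\subsection{Rigidity}
We recall some facts from Deligne's mixed Hodge theory \cite{Del71} (see also \cite{PS08}). Let $Y$ be a smooth complex variety of pure dimension $d$, not necessarily connected. A regular $d$-form on $Y$ is \emph{logarithmic} if it has at most simple poles on a normal crossings compactification, that is, if it is log canonical. Taking cohomology classes identifies the space of logarithmic $d$-forms with
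\[
F^dH^d(Y,\CC)=I^{d,0}\oplus\dots\oplus I^{d,d},
\]
where $I^{p,q}$ denotes Deligne's splitting. Let $\Pi$ be the projection onto $I^{d,d}$. Morphisms of mixed Hodge structures preserve the splitting. Pullbacks and the residue maps $H^d(Y)\to H^{d-1}(E)(-1)$ are such morphisms, so we have the following.
\begin{itemize}
\item[(H1)] The projection $\Pi$ commutes with pullbacks between smooth $d$-dimensional varieties, including restriction to open subsets.
\item[(H2)] It commutes with taking the residue along (an open subset of) any prime divisor of a smooth birational model.
\item[(H3)] If $d\ge1$, it annihilates every form with no poles on a smooth compactification.
\end{itemize}

Consider a weighted family of nonzero vectors $v_i$, and identify the lattice that they generate with $\ZZ^d$. Suppose that $b$ is a positive integer with all $b\mu_i\in\ZZ$. Define
\[
Y:=\Big\{(x,y)\in(\CC^\times)^{d}\times\CC^\times:\ y^b=\prod_i(1-x^{v_i})^{b\mu_i}\Big\},\qquad
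\eta:=\frac1y\,\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_d}{x_d}.
\]

\begin{lemma}\label{lem:pure}
If $\mu$ is free and $\mu(W)\le\dim W$ for all $W$, then $\eta$ is logarithmic and $\Pi\eta=\eta$.
\end{lemma}

\begin{proof}
Let $X$ be a toric variety as in the proof of Lemma~\ref{lem:cover}. Near a point of the orbit belonging to a cone $\sigma$, take toric coordinates $z_l$ transverse to the orbit and logarithmic coordinates $t$ along it. If $v_i\notin\sigma^\perp$, then one of $x^{\pm v_i}$ vanishes on the orbit, so $(1-x^{v_i})^{-1}$ is a unit times a monomial in $z$ with nonnegative exponents. If $v_i\in\sigma^\perp$, then $1-x^{v_i}$ is a unit or a unit times $\ell_i(t)$. So, up to a unit, $\eta$ is locally
\[
\bigwedge_l z_l^{a_l}\frac{dz_l}{z_l}\wedge\prod_{i\in I}\ell_i^{-\mu_i}\,dt
\]
for some index set $I$ and some $a_l\ge0$. By (A), the form $\eta$ is logarithmic.

We prove that $\Pi\eta=\eta$ by induction on $d$; the case $d=0$ is trivial. By (H1), the logarithmic form $\eta':=\eta-\Pi\eta$ transforms like $\eta$ when $y$ is multiplied by a $b$th root of unity. Hence $\eta'=P\eta$, where $P=P(x)$ is regular off the hypersurfaces $x^{v_i}=1$. Along these hypersurfaces $\eta$ has log discrepancy less than $1$, so $P$ cannot have a pole there. Thus $P$ is a Laurent polynomial.

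Suppose that $P\ne0$. Let $\rho$ be the primitive inner normal of a facet of $Z:=Z(\mu)$, and let $E$ be the associated toric divisor. The log discrepancies of $\eta$ and $\eta'$ along $E$ are, respectively,
\[
-\min_Z\rho\qquad\text{and}\qquad\min_{\operatorname{supp}P}\rho-\min_Z\rho .
\]
We claim that the residue of $\eta$ along the divisors above $E$ is fixed by $\Pi$. If $\min_Z\rho<0$, then this residue is zero. Otherwise $\rho(v_i)\ge0$ for all $i$, the vectors with $\rho(v_i)=0$ span $\rho^\perp$, and the other factors $1-x^{v_i}$ equal $1$ on $E$. The cover is then unramified over the generic point of $E$. The residue is a constant multiple of the form attached to the subfamily $\{v_i:\rho(v_i)=0\}$, pulled back along an isogeny of tori. This subfamily is free, so the claim follows from (H1) and induction.

By (H2), the form $\eta'$ has zero residue, and hence no pole, above $E$. Therefore $\min_{\operatorname{supp}P}\rho>\min_Z\rho$. This holds for every facet, so the exponents of $P$ are lattice points in the interior of $Z$. Interior points have the form $\sum_ix_iv_i$ with $0<x_i<\mu_i$, which contradicts freeness.
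\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
First suppose that $\delta=0$ and $\mu$ is rational. Discard the vectors of weight zero; by freeness, the others are nonzero. Restrict to a minimal nonzero subspace $V$ with $\mu(V)\ge\dim V$, and scale the weights down. We may thus assume that the family is balanced and generates $\ZZ^d$.

Suppose that $d\ge2$, and blow up the identity of the torus. Since the total weight is $d$, the form $\eta$ has a simple pole above the exceptional divisor $\mathbb P^{d-1}$. In each standard affine chart, its residue is a nonzero constant multiple of $\prod_i\ell_i^{-\mu_i}$ times the standard volume form. By (A), this residue is klt, so by (H3) it is annihilated by $\Pi$. But Lemma~\ref{lem:pure} and (H2) show that it is fixed by $\Pi$, a contradiction.

So $d=1$. Freeness forces the integers $v_i$ to have the same sign and to satisfy $\sum_i\mu_i|v_i|\le1$. Since $\sum_i\mu_i=1$, they are all equal, as required.

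For the general case, note that the free weight vectors form a closed subset of $[0,1]^m$. Only finitely many lattice points are relevant to freeness in this cube, so the subset is a finite union of rational polytopes. Subdivide them so that the functions
\[
\alpha:=\max\Big(0,\,d-\sum_i\mu_i\Big),\qquad\beta:=\max\Big(0,\,1-\max_v\sum_{i:\,v_i=v}\mu_i\Big)
\]
are affine on each piece. We have shown that $\alpha=0$ implies $\beta=0$ at every vertex. Hence, for some $C$, the inequality $\beta\le C\alpha$ holds at all vertices and therefore everywhere.
\end{proof}

\section{Stability near the maximum}\label{sec:stab}

We now prove Theorem~\ref{thm:stability}. The broad plan is modeled on \cite{CDK26}: lift to a lattice, reduce the rank by the geometry of numbers, and then shrink the junk. An inverse theorem replaces the subset sums of our sequence by the lattice points of a zonotope, which cannot cover the associated torus. Proposition~\ref{prop:norm} then finds a quotient in which the terms take boundedly many values. Theorem~\ref{thm:rigid} extracts the triangular structure from this quotient, one layer at a time. At first the number of junk terms is only $o(n)$, but the structure obtained lets us repeat the argument with a smaller error.

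To avoid a long hierarchy of constants, we work in a nonprincipal ultrapower. The rank $r$ is standard and $n$ is an unbounded integer. Sequences, subgroups, and maps are internal, and \emph{finite} means of standard cardinality. Implied constants are standard. We write $X=o(Y)$ if $X/Y$ is infinitesimal, and $X=\omega(Y)$ if $X>CY$ for every standard $C$. An element is \emph{torsion} if a standard positive integer annihilates it. Each such integer annihilates only finitely many elements of $\ZZ_n^r$. The \emph{rank} of finitely many group elements is the largest number of them satisfying no nontrivial relation with standard integer coefficients.

Let $T$ be a sequence in a subgroup $K\le\ZZ_n^r$. An \emph{$f$-flag of height $d$} in $T$ consists of elements $e_1,\dots,e_d\in K$ generating a copy of $\ZZ_n^d$ and disjoint \emph{layers} $L_1,\dots,L_d\subseteq T$ such that
\[
f(a-e_l)\in\langle e_1,\dots,e_{l-1}\rangle\quad\text{for all }a\in L_l .
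\]

\begin{proposition}\label{prop:induction}
Let $d\ge0$ be standard, and let $T$ be a zero-sum-free sequence in a subgroup $K\le\ZZ_n^r$ of size $O(n^d)$.
\begin{itemize}
\item[(a)] We have $|T|\le dn+O(1)$.
\item[(b)] If $|T|\ge dn-k$ with $1\le k=o(n)$, then $f:=|K|/n^d$ is an integer, and $T$ contains an $f$-flag of height $d$ whose layers have at least $n-O(k)$ terms.
\end{itemize}
\end{proposition}

The case $d=0$ is trivial. For the rest of the section, fix $d\ge1$ and assume the proposition for smaller $d$. Fix $K,T,k$ as in (b); this loses nothing for (a), where we may assume that $|T|\ge dn$ and take $k=1$. A \emph{scale} is an unbounded integer $N$ with $k\le N=o(n)$.

We begin with a rough bound, proved by Girard's argument~\cite{Gir18}.

\begin{lemma}\label{lem:rough}
Let $j\ge1$ be standard. A zero-sum-free sequence in a subgroup $H\le\ZZ_n^r$ of size $o(n^j)$ has length at most $(j-1)n+o(n)$.
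\end{lemma}

\begin{proof}
The $j$th largest invariant factor $n_j$ of $H$ (taken to be $1$ if absent) is $o(n)$. Let $q$ be the largest prime power dividing $n/n_j$, and put $m:=n/q=o(n)$. Then $H':=\{mx:x\in H\}$ embeds in $\ZZ_q^{j-1}$, and $H/H'$ embeds in $\ZZ_m^r$.

Alon and Dubiner~\cite{AD95} proved that, for a constant $c_r$, any $c_rm$ elements of $\ZZ_m^r$ include $m$ with sum zero. So all but $c_rm$ terms of the sequence split into blocks of length $m$ with sums in $H'$. These sums form a zero-sum-free sequence. By the prime power case of \eqref{eq:conj}, there are at most $(j-1)(q-1)$ blocks.
\end{proof}

\subsection{Finding a lattice model}
The following inverse theorem is a standard statement, which we apply by transfer. For sets of integers and of lattice points, results in this spirit appear in \cite{SV06,CFP23,CHMZ26}. The greedy selection in the proof comes from inverse Littlewood--Offord theory~\cite{TV10}.

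\begin{theorem}\label{thm:inverse}
Let $C>0$, and let $N$ be large in terms of $C$. Let $A$ be a sequence in a finite abelian group $G$, and suppose that each subsequence of at most $N$ terms has at most $N^C$ subset sums. Then there are a subsequence $B$ of at most $N$ terms, an element $x\in G$, a subgroup $H$, a homomorphism $\pi:\ZZ^s\to G/H$ with $s=O_C(1)$, and vectors $\tilde a\in\ZZ^s$ with $\pi(\tilde a)=a+H$ for $a\in A\setminus B$, such that the following holds. For every $A'\subseteq A\setminus B$,
\[
\FS(A')\subseteq\bigcup_{u\in\ZZ^s\cap Z(A')}\pi(u)\subseteq\FS(A'\cup B)-x,\qquad\text{where }Z(A'):=\sum_{a\in A'}[0,\tilde a].
\]
\end{theorem}

\begin{proof}
Let $\nu_U$ be the distribution of the sum of a uniformly random subsequence of $U$. If $|U|\le N$, then $\|\nu_U\|_2^2\ge N^{-C}$. Adding a term $a$ to $U$ decreases $\|\nu_U\|_2^2$ by $\frac14\|\nu_U-\nu_U(\cdot-a)\|_2^2$. To \emph{complete} $U$, repeatedly add unused terms $a$ satisfying
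\[
\|\nu_U-\nu_U(\cdot-a)\|_2>N^{-1/3}\|\nu_U\|_2
\]
until none remains. Provided that $|U|\le N/2$ initially, this takes $O_C(N^{2/3}\log N)$ steps.

Put $s_0:=\lceil10C\rceil+1$. Assign subsequences to the vertices of a full binary tree of height $s_0$, always drawing on unused terms. Each leaf receives a completion of the empty sequence. Each other vertex receives a completion of the union of the sequences $U_1,U_2$ at its children. The sequence $B$ at the root has $O_C(N^{2/3}\log N)\le N$ terms.

At some vertex, $g:=\nu_{U_1}*\nu_{U_2}$ satisfies $\|g\|_2^2>N^{-1/10}\|\nu_{U_1}\|_2\|\nu_{U_2}\|_2$, since otherwise induction up the tree would give $\|\nu_B\|_2^2\le N^{-s_0/10}$. Choose $x$ with $g(x)\ge\|g\|_2^2$. Let $Q$ be the set consisting of $0$ and the elements $\pm a$ for $a\in A\setminus B$. By Cauchy--Schwarz, translation by an element of $Q$ changes $g$ pointwise by at most $N^{-1/3}\|\nu_{U_1}\|_2\|\nu_{U_2}\|_2$. Hence
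\begin{equation}\label{eq:seed}
x+\ell Q\subseteq\FS(B),\qquad\ell:=\lfloor N^{1/5}\rfloor .
\end{equation}

We now use a theorem of Tao and Vu \cite[Theorem 1.21]{TV08}. It provides an integer $\kappa=\kappa(s_0)$ such that, whenever $j^{s_0}|Q|\ge\kappa|jQ|$, there is a coset progression
\[
P=H+\{t_1g_1+\dots+t_sg_s:\ t_i\in\ZZ,\ |t_i|\le N_i\},\qquad s<s_0,\quad N_i\in\ZZ_{\ge0},
\]
with $x_1+P\subseteq jQ\subseteq x_2+\kappa P$ for some $x_1,x_2$. By \eqref{eq:seed}, this applies with $j:=\lfloor N^{1/10}\rfloor$. Taking differences gives $Q\subseteq2\kappa P$ and $P\subseteq2jQ$. Let $\pi(t):=\sum_it_ig_i+H$, and choose each lift $\tilde a$ to have $i$th coordinate at most $2\kappa N_i$ in absolute value.

The first inclusion of the theorem is clear. For the second, write a lattice point $u\in Z(A')$ as $\sum_ax_a\tilde a$, where $x_a\in[0,1]$ and at most $s$ of the $x_a$ are fractional. (Take a vertex of the polytope of such representations.) Rounding down shows that $\pi(u)\subseteq\FS(A')+2\kappa s_0P\subseteq\FS(A')+\ell Q$. Now apply \eqref{eq:seed}.
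\end{proof}

Let $N$ be a scale. An \emph{$N$-model} of $T$ consists of a subsequence $T'$ omitting $O(N)$ terms, a homomorphism $\phi:\langle T'\rangle\to\ZZ_n^s$ with $s\ge1$ standard, and vectors $v_a\in\ZZ^s$ representing $\phi(a)$ for $a\in T'$, such that:
\begin{itemize}
\item every proper subspace of $\RR^s$ misses $v_a$ for at least $N$ terms $a$;
\item we have $\sum_{a\in T'}[0,v_a/n]+\ZZ^s\ne\RR^s$.
\end{itemize}

Call $T_0\subseteq T$ \emph{$N$-robust} if it omits $O(N)$ terms, $\FS(T_0)\ne\langle T_0\rangle$, and deleting $O(N)$ further terms never changes $\langle T_0\rangle$. Such subsequences exist. Indeed, by Lemma~\ref{lem:rough}, the largest index in $K$ of a subgroup generated by all but at most $\sqrt{nN}$ terms of $T$ is standard. We may therefore choose a subsequence omitting $O(N)$ terms for which this index is maximal. Deleting one more term $a$ leaves an $N$-robust $T_0$, because $-a\notin\FS(T_0)$.

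\begin{lemma}\label{lem:model}
Let $T_0=A\sqcup B_0\sqcup L$ be $N$-robust, where $|B_0|=O(N)$ and the terms of $L$ lie in a subgroup $H\le\langle T_0\rangle$. Suppose that $\FS(B_0\cup L)$ contains a coset of $H$, and that the subsequences of $A$ of length at most $N$ have $N^{O(1)}$ subset sums modulo $H$. Then $T$ has an $N$-model.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:inverse} to $A$ in $\langle T_0\rangle/H$. We obtain a subsequence $B$, a subgroup $H'\supseteq H$, a map $\pi$ into $\langle T_0\rangle/H'$, and lifts $\tilde a$. As long as a proper subspace of the span of the remaining lifts misses fewer than $N$ of them, delete those terms. This removes $O(N)$ terms from $A\setminus B$ and leaves a sequence $A'$. Put $T':=A'\cup L$, and set $\tilde a:=0$ for $a\in L$.

Let $\Lambda$ be the lattice generated by the lifts of $T'$. By robustness, $\pi$ maps $\Lambda$ onto $\langle T_0\rangle/H'$, and its kernel $\Gamma\le\Lambda$ contains $nu$ for all $u\in\Lambda$. Suppose that $Z(A')+\Gamma$ is the whole span of $\Lambda$. Then $\FS(A'\cup B)$ meets every coset of $H$ in $\langle T_0\rangle$, so $\FS(T_0)=\langle T_0\rangle$, a contradiction. In particular, $\Gamma\neq0$. Identify $\Gamma$ with $\ZZ^s$, put $v_a:=n\tilde a$, and let $\phi$ be induced by multiplication by $n$ on $\Lambda/\Gamma$.
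\end{proof}

Taking $H$ trivial and $A=T_0$ shows that $T$ has an $N$-model for every scale $N\ge\sqrt n$.

\subsection{Reducing to bounded vectors}
A model may have superfluous dimensions and very long vectors. The next lemma disposes of both.

\begin{lemma}\label{lem:bounded}
If $T$ has an $N$-model, then $|T|\le dn+O(N)$. Moreover, for some $1\le c\le d$ there are:
\begin{itemize}
\item a subgroup $K'\le K$ of size $O(n^{d-c})$ containing at least $(d-c)n-O(N)$ terms of $T$;
\item a subsequence $T^*$ of at least $cn-O(N)$ terms outside $K'$ whose values modulo $K'$ form a finite set of rank at most $c$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:norm} to the vectors $v_a/n$, obtaining a norm $h$ with successive minima $\lambda_1\le\dots\le\lambda_s$. Put $\lambda_0:=0$ and
\[
\Phi(y):=|\{a\in T':h(v_a)>y\}|-n\,|\{i:\lambda_i>y\}|,\qquad\text{so that}\quad\int_0^\infty\Phi(y)\,dy\le0 .
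\]
By Minkowski's Second Theorem (see \cite[Chapter 3]{TV06}), there are coordinates $t_1,\dots,t_s$ on $\ZZ^s$ such that $h\asymp\max_i\lambda_i|t_i|$ and every lattice vector of norm less than $\lambda_{i+1}$ lies in $U_i:=\{t_{i+1}=\dots=t_s=0\}$. We will also use the following observation.
\begin{itemize}
\item[($*$)] If $p:\ZZ^s\to\ZZ^c$ is linear and some $c$ of the vectors $p(v_a)$ have determinant $\Delta\ne0$, then the image of $p\circ\phi$ has index at most $|\Delta|$ in $\ZZ_n^c$. Its kernel thus has size $O(|\Delta|n^{d-c})$.
\end{itemize}

Call $j$ a \emph{cut} if $j\in\{0,s\}$ or $\lambda_j=o(\lambda_{j+1})$. Call a cut $j$ \emph{good} if there are terms $a_{j+1},\dots,a_s$ with $h(v_{a_i})=O(\lambda_i)$ whose vectors are independent modulo $U_j$. The cut $s$ is good; let $j$ be the least good cut.

Since $t_l(v_{a_i})=O(\lambda_i/\lambda_l)$, the determinant of the last $s-j$ coordinates of the $v_{a_i}$ is $O(1)$. By ($*$), the last $s-j$ coordinates of $\phi$ have image of finite index. The same follows for the last $s-i$ coordinates whenever $j\le i<s$. Thus the terms with $v_a\in U_i$ lie in a subgroup of size $O(n^{d-s+i})$, and by induction there are at most $(d-s+i)n+O(1)$ of them. Consequently
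\begin{equation}\label{eq:Phi}
\Phi(y)\ge|T'|-dn-O(1)\ge-O(N)\qquad(\lambda_j\le y<\lambda_s).
\end{equation}
Also, $\Phi\ge-sn$ everywhere and $\Phi\ge0$ on $[\lambda_s,\infty)$.

We claim that
\begin{equation}\label{eq:low}
n\lambda_j=O(N\lambda_s).
\end{equation}
Assume that $j>0$, and let $j'$ be the preceding cut. The vectors $v_a$ of norm $O(\lambda_j)$ lie in $U_j$ and have bounded coordinates $t_{j'+1},\dots,t_j$. They do not span $U_j/U_{j'}$, since $j'$ is not good. So a nonzero standard integer form $\psi$ in these coordinates vanishes on all of them. Put $p:=(\psi,t_{j+1},\dots,t_s)$. The linear form
\[
\Delta(v):=\det\big(p(v),p(v_{a_{j+1}}),\dots,p(v_{a_s})\big)
\]
is nonzero and satisfies $\Delta(v)=O(h(v)/\lambda_j)$. At least $N$ terms have $\Delta(v_a)\ne0$; let $\beta$ be the least value of $h(v_a)$ among them.

Suppose first that $\beta=o(n\lambda_j)$. By ($*$), the terms with $h(v_a)=O(\lambda_j)$ lie in a subgroup of size $o(n^{d-s+j})$. Lemma~\ref{lem:rough} then gives $\Phi\ge n/2$ on $[\lambda_j,(4s+1)\lambda_j]$. Hence $0\ge-sn\lambda_j+2sn\lambda_j-O(N\lambda_s)$, which proves \eqref{eq:low}.

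Suppose instead that $n\lambda_j=O(\beta)$. Since $\Phi\ge N$ on $[\lambda_s,\beta)$, we obtain $N(\beta-\lambda_s)\le O(\beta)+O(N\lambda_s)$. As $N$ is unbounded, $\beta=O(\lambda_s)$, and \eqref{eq:low} follows again.

In particular, $\lambda_j=o(\lambda_s)$. By \eqref{eq:Phi} and \eqref{eq:low}, the negative part of $\Phi$ has integral $O(N\lambda_s)$, and hence so does the positive part. Choose $y\in[\lambda_s/2,\lambda_s)$ and $y'\in[\lambda_s,2\lambda_s]$ at which $\Phi=O(N)$. Then \eqref{eq:Phi} gives $|T|\le dn+O(N)$.

Define $c$ by $\lambda_{s-c}\le y<\lambda_{s-c+1}$, and let $K'$ be the kernel of the last $c$ coordinates of $\phi$. It has size $O(n^{d-c})$. The bound on $\Phi(y)$ shows that it contains at least $(d-c)n-O(N)$ terms, and by induction it contains at most $(d-c)n+O(1)$. The bound on $\Phi(y')$ shows that all but $O(N)$ terms have $h(v_a)\le2\lambda_s$. Let $T^*$ consist of those outside $K'$. The last $c$ coordinates of their vectors are bounded, so $T^*$ is as required.
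\end{proof}

\subsection{Lifting zero sums}
The image of a zero-sum-free sequence in a quotient group need not be zero-sum-free. Here we show that sufficiently flexible zero sums do lift from a quotient. Fix a scale $N$, and call $y\in\ZZ_n$ \emph{far} if $\|y\|=\omega(N)$. Nonzero torsion elements are far.

Let $T_1,\dots,T_m$ be finitely many disjoint sequences. The \emph{type} of a subsequence $X$ of their union is $(|X\cap T_p|)_{p\in[m]}$. A vector $x\in\ZZ^m$ is \emph{deep} if $x_p$ and $|T_p|-x_p$ are $\omega(N)$ for all $p$. If the numbers $|T_p|$, $\kappa$, and $\sum_p|T_p|-\kappa$ are all $\omega(N)$, then there is a deep vector with coordinate sum $\kappa$. By adjusting it boundedly, we can also prescribe $x_2,\dots,x_m$ modulo any standard integer.

Let $R\le\ZZ^m$ be generated by finitely many standard vectors. A function $c$ from the terms to $\ZZ_n$ is \emph{tame} if there is a standard $D\ge1$ such that, after deleting $O(N)$ terms, $Dc$ takes a constant value $\alpha_p$ on each $T_p$, and $\sum_pu_p\alpha_p=0$ for all $u\in R$. Write $c(X):=\sum_{a\in X}c(a)$.

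\begin{lemma}\label{lem:switch}
Let $x$ be deep, let $c_1,\dots,c_j$ be finitely many functions that are not tame, and let $z_1,\dots,z_j\in\ZZ_n$. Then there is a nonempty subsequence $X$ with type in $x+R$ such that every $z_i+c_i(X)$ is far.
\end{lemma}

\begin{proof}
By overspill, it suffices to achieve $\|z_i+c_i(X)\|>MN$ for each large standard $M$. A \emph{switch} is a pair $(P,Q)$ of disjoint subsequences of one of two kinds: either $P$ and $Q$ are single terms of the same $T_p$, or their types are the positive and negative parts of a generator of $R$. Its \emph{$i$-value} is $c_i(P)-c_i(Q)$. Since $c_i$ is not tame, outside any $O(N)$ terms there is a switch whose $i$-value is not annihilated by $M!$.

For each $i$ in turn, greedily select switches, disjoint from all earlier ones, so that the set $Y_i$ of subset sums of their $i$-values grows at each step. Stop when $|Y_i|\ge M^2N$ or no available switch enlarges $Y_i$. In the latter case, $Y_i$ is invariant under a subgroup of order greater than $M$. In either case, an interval of length $2MN+1$ contains a proportion at most $3/M$ of $Y_i$.

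Only $O(N)$ terms have been used. Since $x$ is deep, some subsequence of type $x$ contains every selected $Q$, avoids every selected $P$, and has further terms. Replacing $Q$'s by the corresponding $P$'s keeps the type in $x+R$. Independently for each $i$, choose a uniformly random element of $Y_i$ and perform replacements realizing it. The $i$th condition fails with probability at most $3/M$, so a union bound completes the proof.
\end{proof}

We next introduce a cleaned version of a flag. An \emph{$N$-tower of height $j$} consists of elements $e_1,\dots,e_j\in K$ generating a copy $G_j$ of $\ZZ_n^j$, disjoint layers $L_1,\dots,L_j\subseteq T$ with $n-O(N)\le|L_l|\le n$, sets $\cW_l\subseteq[l-1]$, and expressions
\[
a=e_l+\rho(a)+\sum_{i\in\cW_l}c_i(a)e_i\qquad(a\in L_l),
\]
subject to two conditions on each layer $L_l$.
\begin{itemize}
\item[(T1)] The function $\rho$ takes finitely many values. They are all torsion, one of them is $0$, and each is taken $\omega(N)$ times.
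\item[(T2)] For $i\in\cW_l$ and standard $D\ge1$, deleting $O(N)$ terms cannot make $Dc_i$ constant.
\end{itemize}
These conditions survive the deletion of $O(N)$ terms. Let $P_l$ be the finite group generated by the values of $\rho$ on $L_l$. Call $J\subseteq[j]$ \emph{closed} if $\cW_l\subseteq J$ for all $l\in J$. In the next three lemmas, an $N$-tower of height $j$ is fixed.

\begin{lemma}\label{lem:descent}
Let $J$ be the smallest closed set containing $J_0\subseteq[j]$. Let $z=\sum_{l\in J}z_le_l$, where $z_l$ is far for all $l\in J_0$, and let $\rho_l\in P_l$ for $l\in J$. Then $-z+\sum_{l\in J}\rho_l$ is the sum of a subsequence of $\bigcup_{l\in J}L_l$, which is nonempty if $J$ is.
\end{lemma}

\begin{proof}
We treat the indices $l\in J$ in decreasing order, updating $z$ as we go. Suppose that $z_l$ is far when $l$ is reached, and let $\kappa\in[0,n)$ represent $-z_l$. Partition $L_l$ according to the values $\rho^{(1)}=0,\rho^{(2)},\dots,\rho^{(m)}$ of $\rho$, and let $D$ annihilate them. Choose a deep $x$ with $\sum_px_p=\kappa$ and $\sum_px_p\rho^{(p)}=\rho_l$.

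Let $R$ consist of the vectors with coordinate sum zero and all coordinates divisible by $D$. By (T2), none of the $c_i$ with $i\in\cW_l$ is tame. Lemma~\ref{lem:switch} gives a nonempty $X\subseteq L_l$ with sum $\kappa e_l+\rho_l+\sum_{i\in\cW_l}c_i(X)e_i$ such that each $z_i+c_i(X)$ is far. Add this sum, without $\rho_l$, to $z$.

The update makes $z_l$ zero, makes $z_i$ far for $i\in\cW_l$, and changes nothing else. Every index in $J\setminus J_0$ lies in $\cW_{l'}$ for some larger $l'\in J$. So each coordinate is indeed far when it is reached, and the process ends with $z=0$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $T_1,\dots,T_m\subseteq T$ be disjoint from each other and from the tower, with $m\ge1$ standard, and suppose that all terms of $T_p$ have image $g_p$ in $K/G_j$. Let $R$ be generated by the standard relations among the $g_p$. Then there is no deep $x$ such that $\sum_px_pg_p=0$ and $Dx\in n\ZZ^m+R$ for some standard $D\ge1$.
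\end{lemma}

\begin{proof}
Suppose that $x$ exists. Let $y_1,\dots,y_j$ be the coordinates of a projection $K\to G_j$, and delete $O(N)$ terms to witness the tameness of those $y_i$ that are tame. Lemma~\ref{lem:switch} gives a nonempty $X$ with type in $x+R$ such that $y_i(X)$ is far for all other $i$. The sum $z$ of $X$ lies in $G_j$.

For tame $y_i$, the condition $Dx\in n\ZZ^m+R$ shows that $y_i(z)$ is torsion. So every nonzero coordinate of $z$ is far. By Lemma~\ref{lem:descent}, the element $-z$ is a subset sum of the tower. This contradicts the assumption that $T$ is zero-sum-free.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $L\subseteq T$ be disjoint from the tower and have at least $n-O(N)$ terms. Suppose that, for some standard $D\ge1$, the elements $Da$ with $a\in L$ are congruent modulo $G_j$. Then the tower extends to height $j+1$, with $L_{j+1}\subseteq L$ and with $e_{j+1}$ congruent modulo $G_j$ to a term of $L$.
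\end{lemma}

\begin{proof}
Trim $L$ to at most $n$ terms. Let $c_1,\dots,c_j$ be the coordinates of a projection $K\to G_j$, and let $\cW_{j+1}$ be the set of $i$ for which (T2) holds on $L$. After deleting $O(N)$ terms and replacing $D$ by a standard multiple, the elements $a-\sum_{i\in\cW_{j+1}}c_i(a)e_i$ take finitely many values $g_1,\dots,g_m$, each $\omega(N)$ times, and $D(g_p-g_1)=0$ for all $p$. Put $e_{j+1}:=g_1$.

It remains to show that the order $n'$ of $g_1$ modulo $G_j$ is $n$. The $j+1$ layers lie in a subgroup of size $O(n^jn')$, so Lemma~\ref{lem:rough} shows that $n/n'$ is standard. If $n'\le n/2$, choose a deep $x$ with coordinate sum $n'$ and with $x_2,\dots,x_m$ divisible by $D$. Then $x\in(n',0,\dots,0)+R$, where $R$ is as in Lemma~\ref{lem:lift}. This contradicts that lemma.
\end{proof}

Applying Lemma~\ref{lem:extend} to successive layers converts a flag into a tower. More precisely, an $f$-flag with $f$ standard and with layers of at least $n-O(N)$ terms yields an $N$-tower of the same height, lying in the subgroup generated by those layers. The hypothesis of the lemma holds at each step because, inductively, $G_j$ contains a standard positive multiple of each of the first $j$ generators of the flag.

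\subsection{From models to flags}

\begin{proposition}\label{prop:flag}
If $T$ has an $N$-model, then $f=|K|/n^d$ is an integer, and $T$ contains an $f$-flag of height $d$ whose layers have at least $n-O(N)$ terms.
\end{proposition}

\begin{proof}
Take $c,K',T^*$ from Lemma~\ref{lem:bounded}. By the induction hypothesis and the preceding remark, the terms in $K'$ contain an $N$-tower of height $d-c$, with $G_{d-c}$ of finite index in $K'$.

We first extend this tower to height $d$ using layers from $T^*$. Suppose that we have reached height $j<d$. At least $(d-j)n-O(N)$ terms of $T^*$ are unused. The values of $T^*$ modulo $G_j$ form a finite set of rank at most $d-j$, since each extension so far has killed a value that was not torsion. Let $g_1,\dots,g_m$ be these values, and let $T_p$ consist of the unused terms with value $g_p$. Choose standard vectors $v_1,\dots,v_m\in\QQ^{d-j}$ whose linear relations are spanned by the standard relations among the $g_p$.

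Let $M$ satisfy $M=\omega(N)$ and $M=o(n)$. We claim that the weights $\mu_p:=\max(0,|T_p|-M)/n$ are free. If not, there are a nonempty $I$ and $0<x_p<\mu_p$ such that $w:=\sum_{p\in I}x_pv_p$ lies in $\sum_{p\in I}\ZZ v_p$. As $w$ is bounded, it is standard. By transfer,
\[
w=\sum_{p\in I}u_pv_p=\sum_{p\in I}x_p^*v_p
\]
for standard integers $u_p$ and standard positive reals $x_p^*$. With $M':=\sqrt{MN}$, put $x':=(n-M')x+M'x^*$. Both $x'_p$ and $|T_p|-x'_p$ are $\omega(N)$ for $p\in I$. Moreover, $x'-nu$ lies in the real span of the group $R$ generated by the standard relations among $(g_p)_{p\in I}$. Rounding gives a deep vector in $nu+R$, contrary to Lemma~\ref{lem:lift}. This proves the claim.

By Theorem~\ref{thm:rigid}, at least $n-O(M)$ unused terms have the same vector $v_p$. Since $M$ was arbitrary, at least $n-O(N)$ do. These terms differ by torsion modulo $G_j$, so Lemma~\ref{lem:extend} adds a layer.

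We now have a tower of height $d$, and $K=G_d\oplus F$ with $|F|=f$. Form a directed graph on $[d]$, allowing loops. Draw an arc $l\to i$ if $i\in\cW_l$, or if $f\rho(a)\in G_d$ has nonzero $i$th coordinate for some $a\in L_l$. If this graph is acyclic, then reordering the indices so that all arcs point downward gives the desired $f$-flag.

Otherwise, take a shortest directed cycle $\mathcal C$; there are no other arcs among its vertices. Let $l^+$ denote the successor of $l\in\mathcal C$. If $l^+\in\cW_l$, put $\rho_l:=0$. If not, choose $\rho_l:=f\rho(a)$, with $a\in L_l$, whose $l^+$th coordinate is nonzero. Put $z:=\sum_{l\in\mathcal C}\rho_l$, and let $J_0$ index its nonzero coordinates. These coordinates are torsion and hence far.

For each $l\in\mathcal C$, either $l^+\in J_0$, or $l^+\in\cW_l$ and $l^+<l$. By downward induction, the smallest closed set containing $J_0$ contains $\mathcal C$. Lemma~\ref{lem:descent} now expresses $-z+\sum_{l\in\mathcal C}\rho_l=0$ as the sum of a nonempty subsequence, a contradiction.
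\end{proof}

\subsection{Shrinking the junk}
So far we have models only at scales $N\ge\sqrt n$. At smaller scales, short subsequences may have too many subset sums for Theorem~\ref{thm:inverse} to apply. A flag lets us factor out the directions responsible for this.

\begin{lemma}\label{lem:bootstrap}
Let $N$ and $\tau$ be scales with $N\le\tau\le N^2$. If $T$ contains an $f$-flag of height $d$, with $f$ standard and with layers of at least $n-\tau$ terms, then $T$ has an $N$-model.
\end{lemma}

\begin{proof}
Choose an $N$-robust $T_0$, and convert the part of the flag in $T_0$ into a $\tau$-tower. Write $K=G_d\oplus F$, with coordinates $y_1,\dots,y_d$ on the first summand. Call $i\in[d]$ \emph{slow} if, after deleting $O(N)$ terms of $T_0$, every subsequence $B$ of length at most $N$ satisfies $|y_i(\FS(B))|\le N^{O(1)}$. Make these deletions for all slow $i$, and let $J_0$ be the set of indices that are not slow.

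For any standard $C$, we can choose disjoint subsequences $B_i$ ($i\in J_0$) of the remaining terms with $|B_i|\le N$ and $|y_i(\FS(B_i))|>N^C$. Take $C$ large. By the Pigeonhole Principle, there are sets $X_i\subseteq\FS(B_i)$ of size at least $\tau^2$ on which $y_i$ is injective, while the slow coordinates and the $F$-component are constant. Then
\[
X:=\sum_{i\in J_0}X_i\subseteq x_0+\langle e_i:i\in J_0\rangle
\]
for some $x_0$. Let $B_0$ consist of the deleted terms and the $B_i$, and remove its terms from the tower.

Let $J$ be the smallest closed set containing $J_0$. Let $H$ be generated by the $e_l$ and the $P_l$ with $l\in J$, and put $L:=\bigcup_{l\in J}L_l$. The terms of $L$ lie in $H$. We claim that $x_0+H\subseteq\FS(B_0\cup L)$.

Write an element of $H$ as $g+\sum_{l\in J}\rho_l$, with $g\in\langle e_l:l\in J\rangle$ and $\rho_l\in P_l$. Choose the summands of $x\in X$ independently and uniformly, and put $z:=x-x_0-g$. With probability $1-o(1)$, we have $\|y_i(z)\|>\tau^{3/2}$ for all $i\in J_0$. For such $x$, Lemma~\ref{lem:descent} at scale $\tau$ gives $-z+\sum_l\rho_l\in\FS(L)$. Adding $x$ proves the claim.

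An element of $K$ is determined modulo $H$ by its slow coordinates and its $F$-component. So Lemma~\ref{lem:model} applies with $A:=T_0\setminus(B_0\cup L)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:induction}]
The sequence $T$ has a model at the scale $\lceil\sqrt n+k\rceil$. By Lemma~\ref{lem:bounded} and Proposition~\ref{prop:flag}, the number $f=|K|/n^d$ is a standard integer, and some positive integer $\tau=o(n)$ has the following property: We have $|T|\le dn+\tau$, and $T$ contains an $f$-flag of height $d$ with layers of at least $n-\tau$ terms. The property is internal, so we may take $\tau$ minimal.

Suppose that $\tau=\omega(k)$. Then $\tau$ and $N:=\lceil\sqrt\tau+k\rceil$ are scales, and $N=o(\tau)$. Lemma~\ref{lem:bootstrap} gives an $N$-model. Lemma~\ref{lem:bounded} and Proposition~\ref{prop:flag} then show that the property holds with $O(N)$ in place of $\tau$, contradicting minimality. Hence $\tau=O(k)$. This proves (b), and the case $k=1$ proves (a).
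\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Suppose that for each positive integer $C$ there is a counterexample $(n_C,k_C,S_C)$ to the statement with constant $C$. Necessarily $Ck_C<n_C$. In the ultraproduct, $n$ is therefore unbounded and $k=o(n)$. Apply Proposition~\ref{prop:induction} with $K=\ZZ_n^r$ and $d=r$, so that $f=1$. A $1$-flag of height $r$ is exactly the structure required by the theorem. By \L o\'s's Theorem, its conclusion holds with a single constant for infinitely many of the counterexamples, a contradiction.
\end{proof}

\section{Further directions}\label{sec:further}

\subsection{Small moduli}
Our argument does not settle \eqref{eq:conj} for $n<n_0(r)$. Section~\ref{sec:exact} shows that \eqref{eq:conj} holds as soon as $n$ has a prime power factor exceeding $C_rr^2$, so an explicit constant in Theorem~\ref{thm:stability} would make $n_0(r)$ explicit. An elementary proof of Theorem~\ref{thm:rigid} would also be interesting.

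\subsection{Other groups}
Let $F$ be a fixed finite abelian group. Proposition~\ref{prop:induction}(a) gives
\[
\Dav(\ZZ_n^r\oplus F)=rn+O_{r,F}(1)
\]
for all multiples $n$ of the exponent of $F$. The obvious lower bound is not always attained here, even for $F=\ZZ_2$~\cite{GLP12}.

The triangular structure can fail as well. Let $n$ be even, let $u$ generate the last factor of $\ZZ_n^3\oplus\ZZ_2$, and for each $l$ modulo $3$ take $n-1$ terms, divided nearly equally between $e_l$ and $e_l+\frac n2e_{l+1}+u$. This sequence is zero-sum-free, although each layer is nonconstant in the direction of the next. This is why the factor $f$ appears in Proposition~\ref{prop:induction}. It would be interesting to determine the bounded term above, and to extend the method to all groups of rank $3$.

\end{document}
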